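# Beating One Half for Fair Matroid Submodular Maximization

Claude

*Autonomous unpublished manuscript*

## Abstract

In fair matroid submodular maximization, one seeks an independent set of high submodular value that meets a lower and an upper quota for each of several disjoint groups. Mahabadi, Sarkar and Tarnawski showed how to meet a $(1-\varepsilon)$ fraction of every lower quota in expectation, with approximation ratio $0.499\,\varepsilon$. Chekuri, Rohwedder, Singer, Vondrák and Zenklusen then obtained the ratio $1/2-O(\varepsilon)$ for a constant number of groups. Even without lower quotas, no polynomial-time ratio above $1/2$ was known.

For every constant $\varepsilon\in(0,1]$ and any number of groups, we give a polynomial-time $(1/2+10^{-7}\varepsilon)$-approximation. It always respects the matroid and the upper quotas, and it meets a $(1-\varepsilon)$ fraction of every lower quota in expectation. For a constant number of groups, all guarantees hold deterministically. The same method gives a deterministic $(1/2+10^{-7})$-approximation for monotone submodular maximization under two arbitrary matroid constraints. This improves the ratio $1/2-\varepsilon$ of Lee, Sviridenko and Vondrák.

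## 1 Introduction

Selection tasks such as summarizing a dataset or forming a committee are often modeled by a monotone submodular objective and a matroid constraint. When the elements belong to sensitive groups, called *colors*, one may also require that between $\ell_c$ and $u_c$ elements of each color $c$ be selected. The resulting problem is Fair Matroid Monotone Submodular Maximization (**FMMSM**), defined in Section 2.1.

For a matroid constraint alone, the optimal ratio is $1-1/e$ [CCPV11, Fei98]. The upper bounds $u_c$ form a second matroid. For two matroids, the best known polynomial-time ratio is $1/2-\varepsilon$, by the local search of Lee, Sviridenko and Vondrák [LSV10]; see [Ina26] for a recent account.

Lower bounds make the problem harder still. With $\ell_c=u_c=1$, it includes submodular maximization over bipartite perfect matchings. That problem has no constant-factor approximation, assuming the projection games conjecture and $\mathrm{NP}\not\subseteq\bigcap_{\eta>0}\mathrm{ZPTIME}(2^{n^\eta})$ [CRSVZ26]. Constant-factor algorithms must therefore relax the quotas.

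Two earlier results are closest to ours. Below, $\mathrm{OPT}$ is the optimum of FMMSM, and $\mathrm{OPT}_{\rm MatInt}\ge \mathrm{OPT}$ is the optimum without lower bounds.

**Theorem 1.1 ([MST25]).** *For every $\varepsilon\in(0,1)$, a randomized polynomial-time algorithm finds an independent set that respects the upper bounds, has in expectation at least $(1-\varepsilon)\ell_c$ elements of each color $c$, and has expected value at least $0.499\,\varepsilon\cdot\mathrm{OPT}_{\rm MatInt}$.*

That result also guarantees nearly maximum size, with tail bounds on the size and on the total fairness violation.

**Theorem 1.2 ([CRSVZ26]).** *For every constant $\varepsilon>0$, the following can be found in polynomial time.*

- *For two matroids and an integer $K$: a common independent set of size at least $(1-\varepsilon)K$, whose value is at least $1/2-\varepsilon$ times that of every common independent set of size at least $K$.*
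- *For FMMSM with a constant number of colors: an independent set with between $(1-\varepsilon)\ell_c$ and $u_c$ elements of each color $c$, and value at least $(1/2-O(\varepsilon))\,\mathrm{OPT}$.*

### 1.1 Our contributions

We obtain a ratio strictly above $1/2$, with no restriction on the number of colors.

**Theorem 1.3 (informal version of Theorem 3.5).** *For every constant $\varepsilon\in(0,1]$, FMMSM admits a polynomial-time algorithm returning a random set that*

- *is always independent and always respects the upper bounds,*
- *contains at least $(1-\varepsilon)\ell_c$ elements of each color $c$ in expectation,*
- *obeys exponential tail bounds for each color and for the total fairness violation,*
- *has expected value at least $(1/2+10^{-7}\varepsilon)\,\mathrm{OPT}$.*

For $\varepsilon<1$, the second guarantee cannot be made to hold with probability one under the assumptions above, since it would then force a perfect matching. With other parameters, our algorithm also recovers all the guarantees of Theorem 1.1 (Remark 3.6).

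Our second result improves both parts of Theorem 1.2.

**Theorem 1.4 (informal version of Theorem 3.7).** *Both parts of Theorem 1.2 hold, deterministically, with ratio $1/2+10^{-7}\varepsilon$. In particular, monotone submodular maximization under two matroid constraints has a deterministic polynomial-time $(1/2+10^{-7})$-approximation.*

The gain over $1/2$ is small, and the running time is a polynomial of very high degree. What the results show is that $1/2$ is not the threshold of approximability for these problems.

**Our techniques.** Let $S$ be the current solution and $O$ an optimum. Their difference can be fractionally decomposed into short alternating paths and cycles [LSV10, CVZ11]. Together, these exchanges gain about $f(O)-f(S)$ and lose at most $f(S)$, which gives the ratio $1/2$.

Suppose, for intuition, that $f$ is a coverage function. The loss equals $f(S)$ only if, for each covered item, all elements of $S$ covering it are removed together. Covering items several times need not help, because one alternating path can contain all the covering elements. We can split such a path at an element of $S$, but then both halves remove that element, and we pay for it twice.

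We therefore create elements at which splitting is nearly free. We apply random short exchanges for a while, and require the *newly inserted elements on their own* to approach value $f(O)/2$. By the time the old elements have decayed to a fraction $p$ of their value, the new ones are within a fraction $p^2$ of this target. So either the whole solution beats $1/2$, or the old elements have value of order $p$ but add only order $p^2$ to the new ones.

Repeating this produces three old generations that are almost redundant and that all cover a noticeable amount of the same value. We then split every path at every old element. Each piece removes at most two old elements, so it spares one of the three generations entirely. The value common to the three is then not lost in any exchange, and this saving exceeds the cost of splitting.

Throughout, a linear program chooses the rates of the exchanges. Each fairness bound adds one constraint to it, which is why the number of colors is unrestricted.

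**Paper organization.** Section 1.2 covers further related work, and Section 2 fixes notation. Section 3 contains the algorithms and proofs. Section 4 discusses limitations and open problems.

### 1.2 Additional related work

Earlier algorithms for FMMSM guarantee $\lfloor\ell_c/2\rfloor$ elements of each color [EFNTT23], or achieve ratio $1-1/e$ while meeting both the lower and the upper bounds only in expectation [ETNV24]. For common independent sets of exactly prescribed size, a logarithmic approximation is known [CRSVZ26, BN26]. The ratio $1-1/e-\varepsilon$ is attainable in time exponential in a polynomial of the solution size [Ina26]. For the intersection of many matroids, [FW26, ST26] improve on [LSV10].

Several of our tools come from earlier work.

- The path decomposition behind Lemma 3.2 is that of [LSV10]. Random application of such short exchanges appears in [CVZ11]. We reprove the decomposition in the form we need.
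- A process of random swaps achieves $1-1/e$ for one matroid [GKSS26]. Exploiting redundancy in the current solution is also the idea behind non-oblivious local search [FW14].
- Maintaining an explicit distribution of small support is a derandomization technique of Buchbinder and Feldman [BF18].
- Encodings of fairness constraints by two matroids appear in [ETNV24, CRSVZ26].

## 2 Preliminaries

**Submodular functions.** The function $f:2^V\to\mathbb R_+$ is monotone and submodular, and is given by a value oracle. We set $n=|V|$ and $f(X\mid Y)=f(X\cup Y)-f(Y)$. We assume $f(\emptyset)=0$, since our guarantees for $f-f(\emptyset)$ imply those for $f$. The parameter $\varepsilon$ is rational. We write
$$\operatorname{loss}_X(Q)=f(X)-f(X\setminus Q).$$
Given an ordering of $X$, its *marginal vector* is $w_e=f(\{e\}\mid\text{the elements before }e)$. It is non-negative, and $w(T)=f(T)$ for every prefix $T$.

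**Fact 2.1.** *If $w$ is a marginal vector of $X$ and $T\subseteq X$, then $\operatorname{loss}_X(T)\le w(T)\le f(T)$. The first inequality is an equality when $T$ is a suffix.*

*Proof.* Add the elements of $T$ in order, once to $X\setminus T$ and once to $\emptyset$. When $e$ is added, the current set contains all predecessors of $e$ in the first case, and only predecessors of $e$ in the second. Submodularity gives both inequalities. For a suffix, $w(T)=w(X)-w(X\setminus T)=\operatorname{loss}_X(T)$. $\square$

**Matroids.** Matroids are families of independent sets, given by independence oracles. We abbreviate $X\cup\{e\}$ and $X\setminus\{e\}$ to $X+e$ and $X-e$. We use the following standard lemma.

**Lemma 2.2 ([Sch03, 39.13]).** *Let $S$ be independent, $Q\subseteq S$ and $P\cap S=\emptyset$. Join $e\in Q$ to $o\in P$ whenever $S-e+o$ is independent. If this bipartite graph has a unique perfect matching, then $(S\setminus Q)\cup P$ is independent.*

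### 2.1 Fair Matroid Monotone Submodular Maximization (FMMSM)

We are given a matroid $\mathcal I$ on $V$, a partition of $V$ into colors $V_1,\dots,V_C$, and integers $0\le\ell_c\le u_c$. Let $\mathcal U$ be the partition matroid of sets with at most $u_c$ elements of each color $c$. A set $S\in\mathcal U$ is *fair* if $|S\cap V_c|\ge\ell_c$ for all $c$. The *fairness violation* of $S\in\mathcal U$ is
$$\operatorname{fav}(S)=\sum_c\max\{0,\ell_c-|S\cap V_c|\}.$$

Let $\mathrm{OPT}_K$ be the largest value of a fair independent set of size at least $K$. We assume that such a set exists. FMMSM is the case $K=0$, and $\mathrm{OPT}=\mathrm{OPT}_0$. A fair independent set of maximum size can be found in polynomial time [EFNTT23, Appendix C].

## 3 Our algorithm

We first work with two arbitrary matroids $\mathcal I_1,\mathcal I_2$ on $V$ and a positive integer $L$.

**Definition 3.1.** A *move* for $S\in\mathcal I_1\cap\mathcal I_2$ is a pair $(P,Q)$ of sets of size at most $2L$ such that
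$$Q\subseteq S,\qquad P\cap(S\setminus Q)=\emptyset,\qquad (S\setminus Q)\cup P\in\mathcal I_1\cap\mathcal I_2 .$$
For $Z\subseteq S$, a *$Z$-packing* is a vector $\lambda\ge0$, indexed by the moves with $|Q\cap Z|\le2$, such that
$$\sum_{(P,Q)}\lambda_{P,Q}\le n,\qquad \sum_{(P,Q):\,e\in Q}\lambda_{P,Q}\le\begin{cases}1&e\in S\setminus Z,\\2&e\in Z.\end{cases}$$

A move may remove an element and insert it again. We abbreviate $\sum_{(P,Q)}\lambda_{P,Q}$ to $\sum\lambda$. The set $Z$ consists of the elements at which we split paths.

**Lemma 3.2.** *Let $S,O\in\mathcal I_1\cap\mathcal I_2$ and $Z\subseteq S$. There is a $Z$-packing, supported on moves with $P\subseteq O$, such that*
$$\sum_{(P,Q):\,o\in P}\lambda_{P,Q}=1-1/L\qquad\text{for every }o\in O.$$

*Proof.* Replace the elements of $O$ by copies that are parallel to them in both matroids. Moves in the extended matroids project to moves in the original ones, so we may assume $S\cap O=\emptyset$.

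Define a digraph on $S\cup O\cup\{r\}$, where $r$ is a new vertex.

- For $o\in O$ with $S+o\in\mathcal I_1$, add $r\to o$. For every other $o\in O$, add a *1-arc* $e\to o$ for each $e\in S$ with $S-e+o\in\mathcal I_1$.
- For $o\in O$ with $S+o\in\mathcal I_2$, add $o\to r$. For every other $o\in O$, add a *2-arc* $o\to e$ for each $e\in S$ with $S-e+o\in\mathcal I_2$.
- For $e\in S$, add $r\to e$ and $e\to r$.

A subset of $O$ spanned by $S$ in $\mathcal I_1$ is spanned by its in-neighbors. Since it is independent, it has at least as many in-neighbors as elements. By Hall's theorem, some matching of 1-arcs covers all elements of $O$ spanned by $S$ in $\mathcal I_1$. The same holds for 2-arcs and $\mathcal I_2$. Using arcs at $r$, complete these two matchings so that each vertex other than $r$ has in-degree and out-degree one. The result decomposes into simple directed cycles.

Hence there are weights $y_D\ge0$ on the simple directed cycles $D$ such that $\sum_{D\ni v}y_D=1$ for all $v\ne r$. Choose such weights with $\sum_Dy_D$ maximum, and fix a cycle $D$ with $y_D>0$.

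The 1-arcs of $D$ form a matching $M$. We claim that no other matching $M'$ of 1-arcs has the same endpoints. Otherwise, take two copies of $D$ and replace one copy of $M$ by $M'$. In this multigraph, each vertex of $D$ has in-degree and out-degree two. It contains $D$ and a chord, so it contains a cycle shorter than $D$. Remove that cycle and decompose the rest into simple cycles. The total length is $2|D|$, so we obtain at least three cycles in all, and each vertex of $D$ lies on exactly two. Replacing the weight of $D$ by weight $y_D/2$ on each of them contradicts maximality. The same claim holds for 2-arcs.

Now take any $P\subseteq D\cap O$, and let $Q(P)$ be the set of its neighbors along $D$ that lie in $S$. We show that $(S\setminus Q(P))\cup P\in\mathcal I_1\cap\mathcal I_2$. Let $P'$ consist of the elements of $P$ entered by a 1-arc of $D$, and let $Q'$ be the tails of these arcs. Uniqueness passes to submatchings, so Lemma 2.2 gives $(S\setminus Q')\cup P'\in\mathcal I_1$. This set lies in the span of $S$. The only possible element of $P\setminus P'$ is the successor of $r$, which lies outside that span and can therefore be added. Deleting $Q(P)\setminus Q'$ preserves independence. The argument for $\mathcal I_2$ is symmetric.

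It remains to split the cycles. Number the vertices of $D\cap O$ as $1,2,\dots$ in cyclic order. For each $\rho\in\{1,\dots,L\}$, do the following.

1. Discard the vertices whose number is congruent to $\rho$ modulo $L$.
2. Join two remaining vertices of $D\cap O$ if they have a common neighbor along $D$ in $S\setminus Z$.
3. For each connected class $P$, give weight $y_D/L$ to $(P,Q(P))$.

A class is a cyclic interval of undiscarded numbers, so $|P|\le2L-2$ and $|Q(P)|\le|P|+1$. Only the two neighbors at its ends can belong to $Z$. For fixed $D$ and $\rho$, an element of $S\setminus Z$ belongs to at most one set $Q(P)$, and an element of $Z$ to at most two. Each $o\in D\cap O$ is discarded for exactly one $\rho$. Summing over $D$ and $\rho$ gives the required weights on $S$ and $O$. Since every class is nonempty, $\sum\lambda\le|O|\le n$. $\square$

We will record when the elements of the solution were inserted. A *state* is a common independent set $S$ together with a partition into four, possibly empty, *generations* $G_0,G_1,G_2,G_3$. Write $R_i=G_0\cup\dots\cup G_i$, so that $R_3=S$, and define
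$$\Gamma=\sum_{i=0}^3f(G_i)-\sum_{i=1}^3f(R_i).$$

By Fact 2.1, an $\emptyset$-packing has total loss at most $f(S)$. The next lemma shows that splitting at the three older generations improves this bound whenever $\Gamma>0$.

**Lemma 3.3.** *Every $R_2$-packing satisfies $\sum\lambda\operatorname{loss}_S(Q)\le f(S)-\Gamma$.*

*Proof.* Since $|Q\cap R_2|\le2$, we can assign to each move a type $i\in\{0,1,2\}$ with $Q\cap G_i=\emptyset$. Let $y_i(e)$ be the total weight of the moves of type $i$ with $e\in Q$. For $t\in(0,2]$, let $Y_i^t=\{e\in S:y_i(e)\ge t\}$. Then $Y_i^t\cap G_i=\emptyset$.

Order $S$ by increasing $y_i$, and let $v$ be the marginal vector. The sets $Y_i^t$ are suffixes, so Fact 2.1 gives
$$\sum_{\text{type }i}\lambda\operatorname{loss}_S(Q)\le\sum_{e\in S}v_e\,y_i(e)=\int_0^2v(Y_i^t)\,dt=\int_0^2\operatorname{loss}_S(Y_i^t)\,dt.\tag{1}$$

Put $B=G_1\cup G_2$. Let $w$ be the marginal vector of an ordering $G_0,G_3,B$. Let $w'$ be that of an ordering $G_3,G_0,B$ with the same order inside $B$. Then $w=w'$ on $B$.

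For $t\le1$, we use $G_i\subseteq S\setminus Y_i^t$ to obtain
$$\operatorname{loss}_S(Y_i^t)=\operatorname{loss}_S(Y_i^t\setminus G_0)+f(G_0\mid S\setminus Y_i^t)\le w(Y_i^t\setminus G_0)+f(G_0\mid G_i).$$
For $t>1$, the set $Y_i^t$ avoids $G_3$, and we use $\operatorname{loss}_S(Y_i^t)\le w'(Y_i^t)$.

Insert these bounds in (1) and sum over $i$. The elements contribute as follows.

- An element $e\in G_3$ contributes $w_e\sum_iy_i(e)\le w_e$.
- An element $e\in B$ contributes $w_e\sum_iy_i(e)\le2w_e$.
- An element $e\in G_0$ contributes $w'_e\sum_i\max\{y_i(e)-1,0\}\le w'_e$.

Therefore
$$\begin{aligned}\sum\lambda\operatorname{loss}_S(Q)&\le w(G_3\cup B)+w'(G_0\cup B)+f(G_0\mid G_1)+f(G_0\mid G_2)\\&\le[f(S)-f(G_0)]+[f(S)-f(G_3)]+[f(R_1)-f(G_1)]+[f(R_2)-f(G_2)]\\&=f(S)-\Gamma.\qquad\square\end{aligned}$$

All our results follow from the next theorem.

**Theorem 3.4.** *Let $\varepsilon\in(0,1]$. Suppose we are given sets $U_1,\dots,U_m\subseteq V$, targets $b_1,\dots,b_m\ge0$, and $S_0\in\mathcal I_1\cap\mathcal I_2$ with $|S_0\cap U_j|\ge b_j$ for all $j$. Call a random set $O\in\mathcal I_1\cap\mathcal I_2$ admissible if $\mathbb E|O\cap U_j|\ge b_j$ for all $j$.*

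*In deterministic time $n^{O(1/\varepsilon)}\operatorname{poly}(m)$, one can compute an explicit distribution over sets $S\in\mathcal I_1\cap\mathcal I_2$ such that:*

1. *$\mathbb E f(S)\ge(1/2+1.01\cdot10^{-7}\varepsilon)\,\mathbb E f(O)$ for every admissible $O$.*
2. *For some $s=\Theta(\varepsilon^2)$ depending only on $\varepsilon$, for all $j$ and all $u\ge0$,*
$$\mathbb E|S\cap U_j|\ge(1-\varepsilon/25)\,b_j,\qquad \mathbb P\big[|S\cap U_j|\le(1-\varepsilon/25)\,b_j-u\big]\le\exp(-su).$$

*Proof.* Set
$$\delta=10^{-9}\varepsilon,\qquad L=\lceil1/\delta\rceil,\qquad\theta=0.008\,\varepsilon,\qquad s=\ln\Big(1+\frac{\varepsilon}{200L}\Big),$$
$$(M_0,M_1,M_2,M_3)=(\lceil\delta^{-1/2}\rceil,\,2,\,8,\,192).$$

The algorithm maintains a distribution over states and changes it in *steps*. A step has a length $h$, an active generation $g$, and a choice of $Z=\emptyset$ or $Z=R_2$. For each state in the support, we solve the following linear program in the variables $\lambda$ and $\omega$:
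$$\begin{aligned}\text{maximize }\ \omega\quad\text{subject to}\quad&\lambda\text{ is a }Z\text{-packing},\\&\textstyle\sum\lambda\,f(P\mid Y)\ge\omega-f(Y)&&\text{for }Y\in\{S,G_g\},\\&\textstyle\sum\lambda\,|P\cap U_j|\ge(1-1/L)\,b_j&&\text{for all }j.\end{aligned}\tag{LP}$$

From that state, we apply the move $(P,Q)$ with probability $h\lambda_{P,Q}$, and do nothing with the remaining probability. Applying the move deletes $Q$ from all generations and then adds $P$ to $G_g$. We will always have $h\le1/(3n)$, so these probabilities are valid.

We end the step by reducing the support. By passing to a basic feasible solution, we obtain a distribution on at most $m+9$ of the resulting states with the same expectations of
$$f(G_i),\ f(R_i)\quad(0\le i\le3),\qquad\psi_j:=\exp(-s|S\cap U_j|)\quad(1\le j\le m).$$
The analysis tracks only these expectations, so the reduction does not affect it.

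> **Algorithm 1: Exchanges in generations**
>
> 1. Start from the state with $G_0=S_0$ and all other generations empty.
> 2. **Phases $g=0,1,2,3$.** For $k=3n+1,\dots,3nM_g$, take a step of length $1/k$ with active generation $g$ and $Z=\emptyset$.
> 3. **Phase 4.** Take $n$ steps of length $\theta/n$ with active generation $3$ and $Z=R_2$.
> 4. Among all distributions encountered, return one that maximizes $\mathbb Ef(S)$.

There are $O(n/\sqrt\varepsilon)$ steps, and each linear program has $n^{O(L)}$ variables. For rational inputs, the encoding length of the probabilities grows by an additive polynomial in each step; note that $\exp(-s)$ is rational. This gives the running time.

**Feasibility of the linear program.** Fix an admissible $O$. For each outcome of $O$, take the packing of Lemma 3.2. Fact 2.1, applied to $f(\cdot\mid Y)$ and an ordering of $O$, gives
$$\sum\lambda\,f(P\mid Y)\ge(1-1/L)\,f(O\mid Y)\ge(1-1/L)\,f(O)-f(Y).$$
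Also $\sum\lambda|P\cap U_j|=(1-1/L)|O\cap U_j|$. Averaging over the outcomes shows that (LP) is feasible with
$$\omega=(1-1/L)\,\mathbb Ef(O).\tag{2}$$
From now on, $\omega$ denotes this number. Every packing computed by the algorithm satisfies the constraints of (LP) with this $\omega$.

**The effect of one step.** For a function $\varphi$ of the state, define
$$\Delta\varphi=\sum\lambda\,\big[\varphi(\text{state after the move})-\varphi(\text{state})\big].$$
A step changes $\mathbb E\varphi$ by $h\,\mathbb E\Delta\varphi$. Let $\kappa=1$ in phases 0–3 and $\kappa=2$ in phase 4. We claim that
$$\begin{aligned}
\Delta f(G_g)&\ge\omega-2f(G_g),&&&&(3)\\
\Delta f(G_i)&\ge-\kappa f(G_i)&&\text{for }i<g,&&(4)\\
\Delta f(S\mid R_i)&\ge\omega-f(S)-f(S\mid R_i)&&\text{for }i<g\text{ with }Z\subseteq R_i,&&(5)\\
\Delta f(S)&\ge\omega-2f(S)&&\text{in phases 0–3},&&(6)\\
\Delta f(S)&\ge\omega-2f(S)+\Gamma&&\text{in phase 4}.&&(7)
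\end{aligned}$$

For every $Y\subseteq S$, monotonicity and submodularity give
$$f((Y\setminus Q)\cup P)-f(Y)\ge f(P\mid Y)-\operatorname{loss}_Y(Q).$$
By Fact 2.1, $\sum\lambda\operatorname{loss}_Y(Q)$ is at most $\kappa f(Y)$, and at most $f(Y)$ if $Y\cap Z=\emptyset$. Together with (LP), this proves (3), (4) and (6). Bounding the loss by Lemma 3.3 instead proves (7).

For (5), the value of $f(S\mid R_i)$ after a move is at least
$$\begin{aligned}f(P\mid S)+f(S\setminus Q)-f(R_i\setminus Q)&\ge f(P\mid S)+f((S\setminus Q)\cup R_i)-f(R_i)\\&=f(P\mid S)+f(S\mid R_i)-\operatorname{loss}_S(Q\setminus R_i).\end{aligned}$$
Order $S$ with $R_i$ first. Since $Z\subseteq R_i$, Fact 2.1 gives $\sum\lambda\operatorname{loss}_S(Q\setminus R_i)\le f(S\mid R_i)$, and (5) follows.

**Objective value.** If $\omega=0$, there is nothing to prove. Otherwise, scale $f$ so that $\omega=2$. Let $\xi=2.05\cdot10^{-7}\varepsilon$, and suppose for a contradiction that
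$$\mathbb Ef(S)\le1+\xi\quad\text{at all times}.\tag{8}$$

Over phase $g\le3$, the step lengths satisfy
$$\prod(1-h)=1/M_g,\qquad\prod(1-2h)\le1/M_g^2.$$
By (6), the gap $1-\mathbb Ef(S)$ after a step is at most $1-2h$ times the gap before it. Hence $\mathbb Ef(S)\ge1-\delta$ from the end of phase 0 to the end of phase 3.

In the same way, (3) gives $\mathbb Ef(G_g)\ge1-1/M_g^2$ at the end of phase $g$. By (4), each later phase $g'\le3$ retains at least a $1/M_{g'}$ fraction of this expectation. With $p=1/192$, we therefore have at the end of phase 3
$$\mathbb Ef(G_0)\ge\frac{(1-\delta)p}{16},\qquad\mathbb Ef(G_1)\ge\frac{3p}{32},\qquad\mathbb Ef(G_2)\ge\frac{63p}{64},\qquad\mathbb Ef(G_3)\ge1-p^2.\tag{9}$$

We also need upper bounds on $\mathbb Ef(R_i)$. The quantity $(1-\xi)-\mathbb Ef(S\mid R_i)$ equals $1-\xi$ at the end of phase $i$. By (8), its value after a step to which (5) applies is at most $1-h$ times its value before. So if $\pi$ is the product of $1-h$ over the steps since phase $i$, and (5) applied to all of them, then
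$$\mathbb Ef(R_i)=\mathbb Ef(S)-\mathbb Ef(S\mid R_i)\le1+\xi-(1-\pi)(1-\xi)\le\pi+2\xi.\tag{10}$$
For $i=1$, we use (10) at the end of phase 3, where $\pi=p/8$. The bound persists afterwards because $R_1$ only shrinks. For $i=2$, inequality (10) holds throughout phase 4.

Now consider a moment of phase 4 at which steps of total length $t\le\theta$ have been taken in that phase. Over these steps, $\prod(1-2h)\ge1-2t$ and $\prod(1-h)\le1-t+t^2/2$. From (3), (4), (9) and (10), we get
$$\sum_{i=0}^2\mathbb Ef(G_i)\ge(1-2t)\frac{73p}{64}-\delta,\qquad\mathbb Ef(G_3)\ge1-p^2,$$
$$\mathbb Ef(R_1)\le\frac p8+2\xi,\qquad\mathbb Ef(R_2)\le p\Big(1-t+\frac{t^2}2\Big)+2\xi.$$
Combining these with (8), and using $t\le0.008$, gives
$$\mathbb E\Gamma\ge p\Big(\frac1{64}-p-\frac{41}{32}t-\frac{t^2}2\Big)-\delta-5\xi\ge\frac1{192}\Big(\frac1{96}-1.29\,t\Big)-\delta-5\xi.$$

By (7) and (8), the next step changes $\mathbb Ef(S)$ by at least $h(\mathbb E\Gamma-2\xi)$. The sum of $ht$ over the steps of phase 4 is at most $\theta^2/2$. So at the end of that phase,
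$$\mathbb Ef(S)\ge1-\delta+\theta\Big[\frac1{192}\Big(\frac1{96}-0.645\,\theta\Big)-\delta-7\xi\Big].$$
The first term in the bracket is at least $2.737\cdot10^{-5}$, and $\delta+7\xi\le0.144\cdot10^{-5}$. Thus the bracket exceeds $2.59\cdot10^{-5}$, and
$$\mathbb Ef(S)\ge1-10^{-9}\varepsilon+2.07\cdot10^{-7}\varepsilon>1+\xi.$$
This contradicts (8).

Undoing the scaling and using (2), the returned distribution satisfies
$$\mathbb Ef(S)\ge\tfrac12(1+\xi)(1-\delta)\,\mathbb Ef(O)\ge\big(\tfrac12+1.01\cdot10^{-7}\varepsilon\big)\,\mathbb Ef(O).$$

**Lower bounds and tail bounds.** We prove part 2 for every distribution encountered. Fix $j$ and omit it from the notation. Put $a=|S\cap U|$ and $\eta=\varepsilon/100$, so that $2Ls\le\eta$ and $1/L\le\eta$.

A move changes $a$ by $x=|P\cap U|-|Q\cap U|$, where $|x|\le2L$. Hence
$$\exp(-sx)-1\le-sx+s^2x^2\le s\big[(1+\eta)|Q\cap U|-(1-\eta)|P\cap U|\big].$$
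With $c=\kappa(1+\eta)\le3$, the constraints of (LP) imply
$$\Delta\psi\le s\psi\,[\,ca-(1-2\eta)b\,].$$

Let $\beta\le(1-3\eta)b$. Then $c\beta-(1-2\eta)b\le(\kappa-1)b$. Moreover, $s(a-\beta)\psi\le\exp(-s\beta)-\psi$, because $z\le\exp(z)-1$ for all real $z$. Therefore
$$\Delta\psi\le c\,(\exp(-s\beta)-\psi)+(\kappa-1)\,sb\,\psi.$$
Since $hc\le1$, if $\mathbb E\psi\le\exp(-s\beta)$ before a step, then after it
$$\mathbb E\psi\le\big(1+h(\kappa-1)sb\big)\exp(-s\beta)\le\exp\big(-s\,[\beta-h(\kappa-1)b]\big).$$

Initially we may take $\beta=(1-3\eta)b$. Phases 0–3 leave $\beta$ unchanged, and phase 4 lowers it by $\theta b$ in total. As $3\eta+\theta\le\varepsilon/25$, we always have
$$\mathbb E\exp(-sa)\le\exp\big(-s(1-\varepsilon/25)\,b\big).$$
Jensen's inequality gives the bound on the expectation, and Markov's inequality gives the tail bound. $\square$

We now return to FMMSM.

**Theorem 3.5.** *For every constant $\varepsilon\in(0,1]$, there is a polynomial-time algorithm that, given an instance of FMMSM and an integer $K\ge0$, computes an explicit distribution over sets $S\in\mathcal I\cap\mathcal U$ such that:*

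- *$\mathbb Ef(S)\ge(1/2+10^{-7}\varepsilon)\,\mathrm{OPT}_K$;*
- *for every color $c$, $\ \mathbb E|S\cap V_c|\ge(1-\varepsilon)\ell_c$ and $\mathbb P[|S\cap V_c|<(1-\varepsilon)\ell_c]\le\exp(-\Omega(\varepsilon^3\ell_c))$;*
- *$\mathbb E|S|\ge(1-\varepsilon)K$ and $\mathbb P[|S|<(1-\varepsilon)K]\le\exp(-\Omega(\varepsilon^3K))$;*
- *$\mathbb P[\operatorname{fav}(S)>\varepsilon\sum_c\ell_c]\le\exp(-\Omega(\varepsilon^3\sum_c\ell_c))$.*

*Proof.* Make a *marked* and an *unmarked* copy of every element. Let $\mathcal I_1$ be obtained from $\mathcal I$ by making the two copies parallel. Let $\mathcal I_2$ be the partition matroid that allows at most $\ell_c$ marked and at most $u_c-\ell_c$ unmarked elements of each color $c$. The value of a set of copies is the value of its projection to $V$. This function is monotone and submodular.

Every $X\in\mathcal I_1\cap\mathcal I_2$ projects to a set $S\in\mathcal I\cap\mathcal U$ of the same size. Moreover, $\operatorname{fav}(S)$ is at most $\sum_c\ell_c$ minus the number of marked elements of $X$. Conversely, every $S\in\mathcal I\cap\mathcal U$ lifts to a common independent set with $\min\{\ell_c,|S\cap V_c|\}$ marked elements of color $c$.

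Apply Theorem 3.4 with the following sets and targets:

- the marked elements of color $c$, with target $\ell_c$, for each $c$;
- all marked elements, with target $\sum_c\ell_c$;
- all elements, with target $K$.

Let $S_0$ be the lift of a fair independent set of maximum size. The lift of a set attaining $\mathrm{OPT}_K$ is admissible. All claims follow, taking $u=\varepsilon b_j/2$ in the tail bounds. $\square$

**Remark 3.6.** Theorem 3.4 also recovers the main theorem of [MST25]. Let $K$ be the maximum size of a set in $\mathcal I\cap\mathcal U$; as shown there, some fair independent set has this size. Multiply all targets above by $1-0.998\varepsilon$, and use the parameter $\varepsilon/25$. Let $O$ be the lift of a fair independent set of size $K$ with probability $1-0.998\varepsilon$, and the lift of a set attaining $\mathrm{OPT}_{\rm MatInt}$ otherwise. Then $O$ is admissible, so $\mathbb Ef(S)\ge0.499\,\varepsilon\cdot\mathrm{OPT}_{\rm MatInt}$. The guarantees on size and fairness, with their tail bounds, follow from $(1-0.998\varepsilon)(1-\varepsilon/625)\ge1-\varepsilon$.

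### 3.1 Deterministic algorithm

When there are only a constant number of lower bounds, a single set can satisfy all the guarantees.

**Theorem 3.7.** *For every constant $\varepsilon\in(0,1]$, there are deterministic polynomial-time algorithms for the following tasks.*

**(a)** *Given two matroids with a common independent set of size $K$, find $S\in\mathcal I_1\cap\mathcal I_2$ with $|S|\ge(1-\varepsilon)K$ and*
$$f(S)\ge(1/2+10^{-7}\varepsilon)\max\{f(O):O\in\mathcal I_1\cap\mathcal I_2,\ |O|\ge K\}.$$

**(b)** *Given an instance of FMMSM with a constant number of colors, find $S\in\mathcal I\cap\mathcal U$ with $|S\cap V_c|\ge(1-\varepsilon)\ell_c$ for every $c$ and $f(S)\ge(1/2+10^{-7}\varepsilon)\,\mathrm{OPT}$.*

*Taking $K=0$ and $\varepsilon=1$ in (a) gives a $(1/2+10^{-7})$-approximation under two matroid constraints.*

*Proof.* In (a), use the single set $U_1=V$ with target $K$. In (b), use the copies from Theorem 3.5, and let $U_c$ be the marked elements of color $c$, with target $\ell_c$. In both cases, we have $m=O(1)$ disjoint sets $U_j$ with integer targets. Let $O$ be an optimal common independent set meeting all targets.

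Choose a constant $B$ with $m\exp(-s\varepsilon B/2)\le10^{-10}\varepsilon$. Call $j$ *small* if $b_j<B$, and *large* otherwise. By enumeration, we guess two objects:

- a set $F\subseteq O$ consisting of exactly $b_j$ elements of $U_j$ for each small $j$;
- a number $\tau\in[f(O),2f(O)]$.

There are $n^{O(mB)}$ choices for $F$. If $f(O)>0$, a suitable $\tau$ has the form $2^kf(\{e\})$ with $e\in V$ and $0\le k\le\lceil\log_2n\rceil$. If $f(O)=0$, the value guarantee is vacuous and any $\tau$ will do.

Contract $F$ in both matroids. By weighted matroid intersection, find a common independent set $S_0$ with as many elements as possible in the union of the large sets $U_j$. For a correct guess, $S_0$ meets all large targets. In (a), this is because $O\setminus F$ meets the target. In (b), no common independent set has more than $b_j$ elements of $U_j$, and $O\setminus F$ attains this number for every large $j$. We skip guesses for which $F$ is not a common independent set or $S_0$ misses a large target.

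Apply Theorem 3.4 to the contracted matroids, the large targets, and the monotone submodular function
$$f'(X)=\min\{f(F\cup X),\tau\}.$$
For a correct guess, $O\setminus F$ is admissible and $f'(O\setminus F)=f(O)$.

Call an outcome $X$ *good* if $|X\cap U_j|\ge(1-\varepsilon)b_j$ for all large $j$. By the tail bounds and the choice of $B$, the outcome is good with probability at least $1-10^{-10}\varepsilon$. Since $f'\le2f(O)$,
$$\mathbb E\big[f'(X)\,\mathbf 1_{X\text{ good}}\big]\ge\big(\tfrac12+1.01\cdot10^{-7}\varepsilon-2\cdot10^{-10}\varepsilon\big)f(O).$$
So some good $X$ in the support has $f(F\cup X)\ge(1/2+10^{-7}\varepsilon)f(O)$. The small targets are met by $F$. We return the most valuable set $F\cup X$ with $X$ good, over all guesses, projected to $V$ in case (b). $\square$

## 4 Conclusion, limitations, and future work

We showed that, for every fixed $\varepsilon>0$, meeting a $(1-\varepsilon)$ fraction of each lower bound in expectation is compatible with a ratio above $1/2$, for any matroid and any number of colors. The method also passes $1/2$ for the intersection of two arbitrary matroids.

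The contribution is theoretical. Our algorithm enumerates exchanges of size of order $10^9/\varepsilon$, whereas the algorithm of [MST25] has a practical implementation. We therefore report no experiments.

We do not determine the optimal ratio, and three questions remain open.

1. Is the ratio $1-1/e-\varepsilon$ achievable in polynomial time? This would be optimal [Fei98], and we do not know the answer even for bipartite matchings without lower bounds.
2. Can the gain over $1/2$ be made independent of $\varepsilon$? Ours vanishes with $\varepsilon$ because the extra splits in phase 4 also cost fairness.
3. With arbitrarily many colors, can one guarantee $\lfloor(1-\varepsilon)\ell_c\rfloor$ elements of every color with probability one, with a ratio independent of $\varepsilon$?
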